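\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}
\newcommand{\R}{\mathbf{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\begin{document}

\title[Interaction Morawetz estimates for waves]{An interaction Morawetz estimate and global solutions for low regularity semi-linear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35L70}

\begin{abstract}
We prove a scale- and translation-invariant space-time estimate for all defocusing semi-linear wave equations in dimensions $n\geq 4$. When $n=4$ it bounds the $L^5_{t,x}$ norm by the square root of the energy. We deduce polynomial scattering bounds for the energy-critical equation, and global existence for large non-radial data in the critical space $\dot H^\gamma$ when $1-\frac{1}{4n-6}<\gamma<1$. The estimate comes from an interaction Morawetz identity on null hyperplanes.
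\end{abstract}
\maketitle

\section{Introduction}

This paper concerns real-valued solutions of the Cauchy problem
\begin{equation}\label{nlw}
\Box u=F(u),\qquad u(0)=f,\qquad \partial_t u(0)=g
\end{equation}
on $\R\times\R^n$, where $n\geq4$ and $\Box=-\partial_t^2+\Delta$. The non-linearity is defocusing: $F=G'$ for a $C^2$ function $G$ with
\begin{equation}\label{defoc}
0\leq 2G(u)\leq uG'(u).
\end{equation}
Writing $\partial=\nabla_{t,x}$, the conserved energy is
$$E[u](t)=\int_{\R^n}\tfrac12|\partial u|^2+G(u)\,dx .$$
The basic example is
\begin{equation}\label{power}
F(u)=|u|^{p-1}u,\qquad \gamma=\frac n2-\frac2{p-1},
\end{equation}
whose scaling symmetry preserves $\dot H^\gamma\times\dot H^{\gamma-1}$. The values $\gamma=\frac12$ and $\gamma=1$ give the conformally invariant and the energy-critical equations.

Local well-posedness at low regularity was studied in \cite{LS,KT,Tao}. Between the two exponents just mentioned it holds at the critical regularity. Set
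$$q_0=\frac{2(n+1)}{n-1},\qquad q_*=\frac{(n+1)(p-1)}2 .$$

\begin{proposition}\label{known}\cite{LS}
Let $F$ be given by \eqref{power} with $\frac12<\gamma\leq1$, and let $(f,g)\in\dot H^\gamma\times\dot H^{\gamma-1}$. There is a unique maximal solution with $(u,\partial_tu)\in C([0,T^*);\dot H^\gamma\times\dot H^{\gamma-1})$ such that $u\in L^{q_*}_{t,x}$ and $|D|^{\gamma-1/2}u\in L^{q_0}_{t,x}$ on compact subintervals. If $u\in L^{q_*}([0,T^*)\times\R^n)$, then $T^*=\infty$ and $u$ scatters.
\end{proposition}

One would like to know whether these solutions are global, and how large they can become.

For $\gamma=1$ they are global and scatter; see \cite{Gr,SS,BG}, and \cite{BCLPZ} for high dimensions. For radial data the $L^{q_*}$ norm is bounded by a power of the energy \cite{GSV}. Without symmetry, the bounds known to us are either ineffective \cite{BG} or grow faster than any power \cite{Nak,Tao06}.

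For $\gamma<1$ no conservation law controls the critical norm, and global existence is a conjecture. In three dimensions it has been proved for radial data \cite{D2,D3}, and under an a priori bound on the critical norm \cite{DLMM}. Non-radial data with extra regularity are treated in \cite{KPV,MZ,Roy}. For $n\geq4$ we know of no global result that covers all data in the critical space.

A difficulty common to both problems is that the estimate of Morawetz \cite{Mor} has a preferred origin. For Schr\"odinger equations this defect is removed by the interaction Morawetz inequality of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Our main result is a counterpart for waves. Let $Q=Q(x,\ell)$ be the cube with centre $x$ and side $\ell$, let $f_Q$ be the mean of $f$ on $Q$, and put
$$\osc_\ell f(x)=\Big(\frac1{|Q|}\int_Q|f-f_Q|^2\Big)^{1/2}.$$
Up to normalization, the $L^4$ norm of $\osc_\ell f$ is a translation-invariant form of the two-scale norm $X^{4,2}_k$ of \cite{Tao}, with $\ell=2^{-k}$ and with the local mean removed.

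\begin{theorem}\label{main}
Let $n\geq4$, assume \eqref{defoc}, and let $u\in C^2([0,T]\times\R^n)$ be a compactly supported solution of \eqref{nlw} with energy $E$. Then
\begin{equation}\label{main1}
\sum_{\ell\in2^{\mathbf Z}}\ell^{\,n-5}\|\osc_\ell u\|_{L^4_{t,x}}^4\leq C_nE^2,
\end{equation}
and
\begin{equation}\label{main2}
\|u\|_{L^{n+1}_tL^{r_n}_x}\leq C_nE^{1/2},\qquad r_n=\frac{2n(n+1)}{n^2-n-4}.
\end{equation}
The constant depends only on $n$.
\end{theorem}

Thus every defocusing equation obeys the same Strichartz estimate \eqref{main2} as the free equation. There is no smallness assumption, and $F$ may contain a mass term or be energy-supercritical. When $n=4$, \eqref{main2} reads $\|u\|_{L^5_{t,x}}\lesssim E^{1/2}$. We give two applications.

\begin{theorem}\label{critical}
Let $n\geq4$ and $\gamma=1$. The solution of Proposition \ref{known} is global, satisfies \eqref{main1} and \eqref{main2}, and obeys
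$$\int_\R\int_{\R^n}|u|^{\frac{2(n+1)}{n-2}}\,dx\,dt\leq C_n(1+E)^{\frac{n^2-1}6}.$$
\end{theorem}

\begin{theorem}\label{global}
Let $n\geq4$ and $1-\frac1{4n-6}<\gamma<1$. For every $(f,g)\in\dot H^\gamma\times\dot H^{\gamma-1}$ the solution of Proposition \ref{known} is global, and
$$\int_{-T}^T\int_{\R^n}|u|^{q_*}\,dx\,dt\leq C(n,p,f,g)(1+T).$$
\end{theorem}

For $n=4$, Theorem \ref{global} covers $\frac{31}{11}<p<3$. We do not reach the whole conjectured range $\gamma\geq\frac12$, and we do not prove scattering for $\gamma<1$. None of our results applies when $n=3$.

We describe the idea for $n=4$, ignoring boundary terms. Foliate space-time by the null hyperplanes $t-x_1=\tau$. Each is ruled by parallel light rays, labelled by $y=(x_2,x_3,x_4)$. Let $\rho(\tau,y)$ and $m(\tau,y)$ be the integrals of $|(\partial_t+\partial_1)u|^2$ and $|u|^2$ along the ray. The Lagrangian has no sign, which is the usual obstacle to an interaction estimate. After integration along the ray, however, it becomes a non-negative pressure plus $-\frac14\Delta_ym$. The conservation laws then look like those of a defocusing Schr\"odinger equation in $y\in\R^3$, with $\tau$ as time, and the argument of \cite{CKSTT} gives
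$$\iint\rho\,m\,dy\,d\tau\lesssim E^2 .$$
On each ray $\sup|u|^4\lesssim\rho m$. Using five independent null directions and the Loomis--Whitney inequality, one arrives at $\|u\|_{L^5}\lesssim E^{1/2}$.

The Galilean structure of null hyperplanes is familiar in physics \cite{Sus}. The Morawetz computation in terms of conservation laws follows \cite{CKSTT,TVZ}; see also \cite{CGT,PV}. It needs $-\Delta^2|y|\geq0$, which is the reason for the restriction $n\geq4$.

For Theorem \ref{global} we truncate in frequency, as in the methods of \cite{Bo,Imethod}. The energy flux of the low-frequency part through light cones gives a smoothing estimate, in the sense of Kato \cite{Kato}, for the high-frequency part. It holds for all time, and plays the role of the long-time Strichartz estimates of \cite{D1}. Since $F$ is not smooth, low frequencies also radiate into high ones each time they concentrate. We use \eqref{main1} to count these events.

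Section 2 contains notation and the flux and smoothing estimates. Section 3 proves Theorem \ref{main}, in a form that allows an error term in the equation. The two applications are proved in Section 4.

\section{Notation and preliminaries}

We put $d=n-1\geq3$. The letters $K,L,N,\ell,R$ denote elements of $2^{\mathbf Z}$. For a function of space and time, $\|\cdot\|_q$ is the $L^q_{t,x}$ norm on the slab under consideration. We write $f^h(x)=f(x-h)$.

The operator $P_{\leq K}$ has symbol $\varphi(\xi/K)$, where $\varphi$ is smooth and radial, equals $1$ on $|\xi|\leq1$, and vanishes for $|\xi|\geq2$. Let
$$P_K=P_{\leq K}-P_{\leq K/2},\qquad u_K=P_Ku,\qquad \vec u_K=(u_K,K^{-1}\partial_tu_K).$$
We write $U_K(t)$ for any operator $e^{\pm it|D|}\chi(|D|/K)$, with $\chi$ taken from a fixed finite subset of $C_c^\infty(0,\infty)$. By stationary phase, the kernel of $U_1(t)$ is
\begin{equation}\label{kernel}
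O\big(\langle t\rangle^{-d/2}\langle|t|-|x|\rangle^{-2}\big).
\end{equation}
For an interval $I$ with left endpoint $t_I$, let
$$\DD_KH(t)=\int_{t_I}^tU_K(t-t')H(t')\,dt' .$$
By Duhamel's formula, on $I$ the components of $\vec u_K$ are finite sums of terms $U_K(t-t_I)\vec u_K(t_I)$ and $K^{-1}\DD_KP_K\Box u$.

Suppose $q\geq2$, $2\leq r<\infty$ and $\frac2q+\frac dr\leq\frac d2$, and put $s=\frac n2-\frac nr-\frac1q$. The Strichartz estimates \cite{KT} state that
\begin{equation}\label{strich}
\|U_K(t)f\|_{L^q_tL^r_x}\lesssim K^s\|f\|_2,\qquad
\|\DD_KH\|_{L^q_tL^r_x}\lesssim K^{s+\frac12}\|H\|_{q_0'} .
\end{equation}
For $q=r=q_0$ one has $s=\frac12$, and for $q=r=q_*$ one has $s=\gamma$. Combining \eqref{strich} with the fractional chain rule \cite{CW} and Littlewood--Paley theory gives, for the solutions of Proposition \ref{known},
\begin{multline}\label{besov}
\Big(\sum_KK^{2(\gamma-s)}\|\vec u_K\|_{L^q_tL^r_x}^2\Big)^{1/2}\\
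\lesssim\|(u,\partial_tu)(t_I)\|_{\dot H^\gamma\times\dot H^{\gamma-1}}+\|u\|_{q_*}^{p-1}\big\||D|^{\gamma-\frac12}u\big\|_{q_0}.
\end{multline}

We also use the Christ--Kiselev lemma \cite{CK}. It says that if an operator with an operator-valued kernel is bounded from $L^{q_1}_t$ to $L^{q_2}_t$ with $q_1<q_2$, then so is its restriction to $t'<t$.

\begin{lemma}\label{osc}
If $f\in L^r(\R^n)$ for some $2\leq r<\infty$, then
\begin{gather}
\|P_Kf\|_4\lesssim\|\osc_{1/K}f\|_4,\label{osc1}\\
\sup_x\Big(\ell^{-n}\int_{Q(x,\ell)}|f|^2\Big)^{1/2}\lesssim\sum_{\ell'\geq\ell}(\ell')^{-n/4}\|\osc_{\ell'}f\|_4 .\label{osc2}
\end{gather}
\end{lemma}

\begin{proof}
By scaling take $K=1$. Choose $\chi\in C_c^\infty(Q(0,1))$ with mean zero and $\hat\chi\neq0$ on $\frac12\leq|\xi|\leq2$. Then $\|P_1f\|_4\lesssim\|\chi*f\|_4$ and $|\chi*f|\lesssim\osc_1f$, which gives \eqref{osc1}.

For \eqref{osc2}, telescope the means over the cubes $Q(x,\ell')$, which tend to zero as $\ell'\to\infty$. This bounds the local average at $x$ by $\sum_{\ell'\geq\ell}\osc_{\ell'}f(x)$. Finally, $\osc_{\ell'}f(x)\lesssim\osc_{2\ell'}f(x')$ for all $x'\in Q(x,\ell')$.
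\end{proof}

Next let $v\in C^2([0,T]\times\R^n)$ be a compactly supported solution of
\begin{equation}\label{approx}
\Box v=F(v)+H,
\end{equation}
and define
\begin{equation}\label{ER}
\begin{split}
\EE&=E[v](0)+\iint|H||\partial v|\,dx\,dt,\\
\RR&=\iint\big(G(v)-\tfrac12v(F(v)+H)\big)_+\,dx\,dt .
\end{split}
\end{equation}
If $H=0$, then $\EE$ is the energy, and $\RR=0$ by \eqref{defoc}.

\begin{lemma}\label{flux}
We have $E[v](t)\leq\EE$ on $[0,T]$. If $\phi$ is Lipschitz with $|\nabla\phi|=1$ almost everywhere, and $\tilde v(x)=v(\phi(x),x)$, then
$$\int_{0<\phi<T}\tfrac12|\nabla\tilde v|^2+G(\tilde v)\,dx\leq\EE .$$
\end{lemma}

\begin{proof}
The energy density $e$ satisfies $\partial_te-\nabla\cdot(v_t\nabla v)=-Hv_t$. The first claim follows by integration over a slab. For the second, integrate over $0<t<\min(\phi(x),T)$. The flux density through $t=\phi(x)$ is $e+v_t\nabla v\cdot\nabla\phi=\frac12|\nabla\tilde v|^2+G(\tilde v)$.
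\end{proof}

The next lemma converts bounds on light cones into weighted $L^2$ estimates. By a cone we mean a surface $t=t_0\pm|x-x_0|$, with the measure $dx$.

\begin{lemma}\label{smoothing}
Let $1\leq b<\frac{n+1}2$ and $\beta=\frac{n+1}{2b}-1$. Suppose that $W_1,W_2\geq0$ on $I\times\R^n$ satisfy
$$\int_\Gamma W_i^b\leq\Phi\quad\text{for all cones }\Gamma,\qquad
\sup_xK^n\int_{Q(x,1/K)}W_i(t)\leq\omega(t).$$
Then for every $\Lambda\geq1$ the operator $W_1^{1/2}\DD_KW_2^{1/2}$ has norm
\begin{equation}\label{smooth}
\lesssim\sup_{I'\subset I,\ |I'|\leq\Lambda/K}\int_{I'}\omega\,dt+K\Lambda^{-\beta}(K^{n-2b}\Phi)^{1/b}
\end{equation}
on $L^2(I\times\R^n)$. The same holds if the integral defining $\DD_K$ is taken over all of $I$.
\end{lemma}

\begin{proof}
By scaling take $K=1$. A function $f$ of bounded frequency satisfies $\sum_Q\sup_Q|f|^2\lesssim\|f\|_2^2$, the sum being over a tiling by unit cubes. Hence $W_1(t)^{1/2}U_1(t-t')W_2(t')^{1/2}$ has norm $O(\omega(t)^{1/2}\omega(t')^{1/2})$ on $L^2_x$. By Schur's test in time, the region $|t-t'|\leq\Lambda$ contributes the first term of \eqref{smooth}.

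Let $A_\lambda$ be the part of $\DD_1$ with $\lambda<|t-t'|\leq2\lambda$, where $\lambda\geq1$. Its norm on $L^2_{t,x}$ is $O(\lambda)$. For fixed $(t,x)$, foliate by the cones $t'=t\pm(|x-x'|+s)$, $s\in\R$. By \eqref{kernel}, the integral of $W_i^b$ against the modulus of the kernel is $O(\lambda^{-d/2}\Phi)$. Schur's test therefore gives $\|W_1^{b/2}A_\lambda W_2^{b/2}\|\lesssim\lambda^{-d/2}\Phi$. The three lines lemma, applied to $W_1^{bz/2}A_\lambda W_2^{bz/2}$, yields
$$\|W_1^{1/2}A_\lambda W_2^{1/2}\|\lesssim\lambda^{1-1/b}(\lambda^{-d/2}\Phi)^{1/b}=\lambda^{-\beta}\Phi^{1/b}.$$
Now sum over $\lambda=2^j\Lambda$, $j\geq0$.
\end{proof}

\section{Two-scale Morawetz estimates}

In this section $v$ is a compactly supported $C^2$ solution of \eqref{approx} on $[0,T]\times\R^n$, and implicit constants depend only on $n$. Write $x=(x_1,y)$ with $y\in\R^d$, and put
$$\psi(\tau,t,y)=v(t,t-\tau,y).$$
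With $\nabla$ and $\Delta$ now acting in $y$, the equation becomes
\begin{equation}\label{lf}
\psi_{tt}+2\psi_{t\tau}-\Delta\psi+F(\psi)+H=0 .
\end{equation}
Define the following functions of $(\tau,y)$:
\begin{gather*}
\rho=\int_0^T\psi_t^2\,dt,\qquad m=\int_0^T\psi^2\,dt,\\
J_j=-\int_0^T\psi_t\psi_j\,dt,\qquad \Sigma_{jk}=\int_0^T\psi_j\psi_k\,dt .
\end{gather*}
Here $j,k$ index the $y$ variables, and repeated indices are summed. Lemma \ref{flux} with $\phi=\tau+x_1$, together with Cauchy--Schwarz, gives
\begin{equation}\label{mass}
\sup_\tau\int_{\R^d}\rho+|J|\,dy\lesssim\EE .
\end{equation}

For $R>0$ let $a(y)=(R^2+|y|^2)^{1/2}$. This function is convex, and satisfies $|\nabla a|\leq1$, $0\leq\Delta a\leq d/a$ and
\begin{equation}\label{bilap}
-\Delta^2a=\frac{(d-1)(d-3)}{a^3}+\frac{6(d-3)R^2}{a^5}+\frac{15R^4}{a^7}\geq0 .
\end{equation}

\begin{proposition}\label{morawetz}
We have
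$$\int_\R\iint(-\Delta^2a)(y-y')\,m(\tau,y)\rho(\tau,y')\,dy\,dy'\,d\tau\lesssim\EE^2+\frac{\EE\RR}R .$$
\end{proposition}

\begin{proof}
Let $\mathcal L=\frac12\psi_t^2+\psi_t\psi_\tau-\frac12|\nabla\psi|^2-G(\psi)$. Multiplying \eqref{lf} by $\psi_t$, $\psi_j$ and $\psi$ gives the three identities
\begin{align*}
\partial_\tau(\psi_t^2)-\partial_j(\psi_t\psi_j)&=-\partial_t\big(\tfrac12\psi_t^2+\tfrac12|\nabla\psi|^2+G\big)-H\psi_t,\\
-\partial_\tau(\psi_t\psi_j)+\partial_k(\psi_j\psi_k)+\partial_j\mathcal L&=\partial_t\big((\psi_t+\psi_\tau)\psi_j\big)+H\psi_j,\\
\mathcal L+\tfrac14\Delta(\psi^2)&=\tfrac12\psi(F+H)-G+\tfrac12\partial_t\big(\psi(\psi_t+2\psi_\tau)\big).
\end{align*}
No $\tau$ derivative falls on $\psi^2$ in the last line, apart from a term which is a total derivative in $t$. Integrating in $t$ we obtain
\begin{equation}\label{hydro}
\begin{split}
\partial_\tau\rho+\partial_jJ_j&=\mu,\\
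\partial_\tau J_j+\partial_k\Sigma_{jk}+\partial_j\big(\Pi+\pi-\tfrac14\Delta m\big)&=\nu_j,
\end{split}
\end{equation}
where
\begin{align*}
\Pi&=\int_0^T\tfrac12\psi(F+H)-G\,dt,\qquad\quad
\pi=\tfrac12\big[\psi(\psi_t+2\psi_\tau)\big]_{t=0}^{t=T},\\
\mu&=-\big[\tfrac12\psi_t^2+\tfrac12|\nabla\psi|^2+G\big]_{t=0}^{t=T}-\int_0^TH\psi_t\,dt,\\
\nu_j&=\big[(\psi_t+\psi_\tau)\psi_j\big]_{t=0}^{t=T}+\int_0^TH\psi_j\,dt .
\end{align*}
At fixed $t$ we have $d\tau\,dy=dx$. Hence
\begin{equation}\label{sources}
\iint|\mu|+|\nu|\,dy\,d\tau\lesssim\EE,\qquad \iint\Pi_-\,dy\,d\tau\leq\RR .
\end{equation}
Since $d\geq3$, Hardy's inequality on $\R^d$ gives
\begin{equation}\label{hardy}
\int_\R\sup_{y'}\int\frac{|\pi(\tau,y)|}{|y-y'|}\,dy\,d\tau
\lesssim\sum_{t=0,T}\int_\R\|\partial v(t,x_1,\cdot)\|_{L^2_y}^2\,dx_1\lesssim\EE .
\end{equation}

Now consider
$$M(\tau)=\iint a_j(y-y')J_j(\tau,y)\rho(\tau,y')\,dy\,dy' .$$
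Let a prime denote evaluation at $y'$. From \eqref{hydro} and integration by parts,
\begin{align*}
\frac{dM}{d\tau}={}&\iint a_{jk}\,(\Sigma_{jk}\rho'-J_jJ_k')-\frac14\iint\Delta^2a\;m\rho'\\
&+\iint\Delta a\,(\Pi+\pi)\rho'+\iint a_j\,(\nu_j\rho'+J_j\mu').
\end{align*}
The first integral is non-negative. Indeed, after symmetrizing in $y,y'$ and diagonalizing the matrix $(a_{jk})$, it suffices to show for each unit vector $e$ that
$$\Sigma_{ee}\rho'+\Sigma_{ee}'\rho\geq2J_eJ_e' .$$
This follows from the Cauchy--Schwarz inequality $J_e^2\leq\rho\Sigma_{ee}$.

Since $v$ has compact support, $M$ vanishes for large $|\tau|$, so $dM/d\tau$ has integral zero. By \eqref{mass} and \eqref{sources}, the term containing $\Pi$ contributes at least $-C\EE\RR/R$, and the terms containing $\mu,\nu$ contribute $O(\EE^2)$. By \eqref{mass} and \eqref{hardy}, the term containing $\pi$ also contributes $O(\EE^2)$. The claim follows.
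\end{proof}

To return to the original coordinates we need an elementary inequality along light rays.

\begin{lemma}\label{line}
Let $\theta$ be a $C^1$ function from $[0,T]$ to a Hilbert space, and put $A=\|\theta\|_2^2$ and $B=\|\theta'\|_2^2$. Define $\delta_s\theta(t)=\theta(t+s)-\theta(t)$ on $[0,T-s]$. Then
$$\|\delta_s\theta\|_4^4\leq4sAB,\qquad \int_0^T\|\delta_s\theta\|_4^4\,\frac{ds}{s^2}\lesssim AB .$$
\end{lemma}

\begin{proof}
We have $\|\delta_s\theta\|_\infty^2\leq sB$ and $\|\delta_s\theta\|_2^2\leq\min(4A,s^2B)$. This gives the first claim. It also controls the range $s\leq s_0=(A/B)^{1/2}$ in the second. If $s_0<T$, then $\|\theta\|_\infty^2\leq A/T+2\sqrt{AB}\leq3\sqrt{AB}$. Thus $\|\delta_s\theta\|_4^4\lesssim A\sqrt{AB}$, which controls the range $s\geq s_0$.
\end{proof}

\begin{proposition}\label{twoscale}
For every $R$,
$$\sum_{\ell\geq R}\ell^{\,n-5}\|\osc_\ell v\|_4^4\lesssim\EE^2+\frac{\EE\RR}R .$$
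\end{proposition}

\begin{proof}
At each time, Poincar\'e's inequality gives $\|\osc_\ell v\|_{L^2_x}^2\lesssim\ell^2\EE$ and $\|\osc_\ell v\|_{L^\infty_x}^2\lesssim\ell^{2-n}\EE$. The scales $\ell>T$ therefore contribute $O(\sum_{\ell>T}T\ell^{-1}\EE^2)=O(\EE^2)$.

Let $\ell\leq T$. Changing one coordinate at a time, we have
$$(\osc_\ell v)^2(t,x)\lesssim\sum_{i=1}^n\ell^{-n-1}\int_0^\ell\int_{Q(x,\ell)}|v(t,x'+se_i)-v(t,x')|^2\,dx'\,ds .$$
At least one of the times $t\pm s/2$ lies in $[0,T]$. Insert the point $(t\pm s/2,\,x'+se_i/2)$. The difference above then becomes a sum of two increments along the null directions $(1,\pm e_i)$, each over a time $s/2$.

By symmetry we need only treat the direction $(1,e_1)$. Let $\langle\cdot\rangle_\ell$ denote the average in $y$ over the cube of side $\ell$. By Jensen's inequality in $s$ and $x_1'$, it suffices to bound
$$S=\sum_{R\leq\ell\leq T}\ell^{\,n-6}\int_0^\ell\iiint\big\langle|\delta_s\psi|^2\big\rangle_\ell^2\,dt\,dy\,d\tau\,ds,$$
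where $\delta_s$ acts in $t$.

Suppose $d\geq4$. Apply the first part of Lemma \ref{line} to $\theta(t)=\psi(\tau,t,\cdot)$, in the normalized $L^2$ space of the cube. This gives
\begin{align*}
S&\lesssim\sum_{\ell\geq R}\ell^{\,d-3}\iint\langle m\rangle_\ell\langle\rho\rangle_\ell\,dy\,d\tau\\
&\lesssim\iiint\sum_{\ell\geq R}\ell^{-3}\,\mathbf 1_{|y-y'|\leq\sqrt d\,\ell}\;m\rho'\,dy\,dy'\,d\tau .
\end{align*}
The inner sum is $O(a(y-y')^{-3})$. The claim follows from \eqref{bilap} and Proposition \ref{morawetz}.

Suppose $d=3$. For $\ell\geq R$, the operator $\langle\cdot\rangle_\ell$ is an average of translates of $\langle\cdot\rangle_R$. By Jensen's inequality we may therefore replace it by $\langle\cdot\rangle_R$. Since $\sum_{\ell\geq s}\ell^{-2}\lesssim s^{-2}$, the second part of Lemma \ref{line} gives
$$S\lesssim\iint\langle m\rangle_R\langle\rho\rangle_R\,dy\,d\tau\lesssim R^{-3}\iiint_{|y-y'|\leq\sqrt3R}m\rho'\,dy\,dy'\,d\tau .$$
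Now use the last term of \eqref{bilap} and Proposition \ref{morawetz}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Taking $H=0$ and letting $R\to0$ gives \eqref{main1}. We show that \eqref{main2} holds for any function that satisfies \eqref{main1} and $\sup_t\|\nabla u\|_2^2\lesssim E$. By homogeneity we may take $E=1$. Let
$$g_1=\sup_KK^{(5-n)/4}|u_K|,\qquad g_2=\sup_KK|u_K| .$$
Then $\|g_1\|_{L^4_{t,x}}\lesssim1$ by \eqref{osc1}, and $\|g_2\|_{L^\infty_tL^2_x}\lesssim1$. Bernstein's inequality gives $|u_K|\lesssim K^{(n-2)/2}$.

If $n=4$, then $|u|\lesssim\sum_K\min(K^{-1/4}g_1,K)\lesssim g_1^{4/5}$. If $n\geq5$, take geometric means of the three bounds to get
$$|u_K|\lesssim g_1^{\frac4{n+1}}\min\Big(K^{-\frac2{n+1}}g_2^{\frac{n-3}{n+1}},\,K^{\frac{n-4}2}\Big),$$
and sum in $K$. In both cases
$$|u|\lesssim g_1^{\frac4{n+1}}g_2^{\frac{n-4}n}.$$
Since $\frac1{r_n}=\frac1{n+1}+\frac{n-4}{2n}$, H\"older's inequality gives \eqref{main2}.
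\end{proof}

\section{Proof of the global results}

Let $u$ be a solution as in Proposition \ref{known}, and let $T<T^*$. By time reversal it suffices to consider positive times. We abbreviate $P=p-1\leq2$. Implicit constants may now depend on $n$ and $p$.

The truncation $v=P_{\leq N}u$ solves \eqref{approx} with
$$H=P_{\leq N}F(u)-F(v)=\int k(h)\big(F(u^{h/N})-F(v)\big)\,dh,$$
where $k$ is the kernel of $P_{\leq1}$. Put $D_h=u^{h/N}-v$. Then
\begin{equation}\label{H}
|H|\lesssim\int|k(h)|\big(|u^{h/N}|^P+|v|^P\big)|D_h|\,dh .
\end{equation}
In particular $|vH|\lesssim\int|k(h)|(|v|^p|D_h|+|v||D_h|^p)\,dh$. Since $\frac12vF(v)-G(v)$ is a positive multiple of $|v|^{p+1}$, Young's inequality gives
\begin{equation}\label{R}
\RR\lesssim\int|k(h)|\,\|D_h\|_{p+1}^{p+1}\,dh .
\end{equation}

Although $v$ is not compactly supported, Lemma \ref{flux} and Proposition \ref{twoscale} apply to it. Indeed $u\in C_tL^{nP/2}_x$ by Sobolev embedding, and $p\leq nP/2\leq p+1$. Hence $v$ is $C^2$, and
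$$\partial v\in C_tL^2_x,\qquad v\in C_t(L^{p+1}_x\cap L^\infty_x),\qquad H\in C_t(L^{(p+1)/p}_x\cap L^2_x).$$
Replace $v$ by $\varphi(x/\lambda)v$ and let $\lambda\to\infty$. The quantities \eqref{ER} converge, by dominated convergence and Hardy's inequality. The conclusions then pass to $v$ by Fatou's lemma.

\begin{proof}[Proof of Theorem \ref{critical}]
By \eqref{besov}, the sequence $K^{1/2}\|\vec u_K\|_{q_0}$ is square summable. Hence, as $N\to\infty$,
$$\|\partial v\|_{q_0}=O(N^{1/2}),\qquad \int|k(h)|\,\|D_h\|_{q_0}\,dh=o(N^{-1/2}).$$
Since $\frac P{q_*}+\frac2{q_0}=1$, \eqref{H} and H\"older's inequality show that $\EE\to E$. Since $u\in L^{p+1}([0,T]\times\R^n)$, \eqref{R} shows that $\RR\to0$. Let $N\to\infty$ and then $R\to0$ in Proposition \ref{twoscale}. We obtain \eqref{main1}, and also $E[u](t)\leq E$. Therefore \eqref{main2} holds on $[0,T^*)$.

Let $I\subset[0,T^*)$ be a compact interval on which $\|u\|_{q_*}$ equals a small constant $\eta_0$. Apply \eqref{besov} first with $q=r=q_0$, absorbing the last term, and then with $(q,r)=(2,\frac{2n}{n-3})$. This gives $\|u\|_{L^2_tL^{2n/(n-3)}_x}\lesssim E^{1/2}$ on $I$. By H\"older's inequality,
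$$\eta_0\lesssim\|u\|_{L^{n+1}_tL^{r_n}_x(I)}^{\frac3{n-1}}\,E^{\frac{n-4}{2(n-1)}} .$$
Thus $I$ contributes $\gtrsim E^{-(n+1)(n-4)/6}$ to $\|u\|_{L^{n+1}_tL^{r_n}_x}^{n+1}$. By \eqref{main2}, there are at most $O(E^{(n^2-1)/6})$ such intervals with disjoint interiors. This proves the stated bound on $[0,T^*)$, and Proposition \ref{known} gives $T^*=\infty$.
\end{proof}

The rest of the section proves Theorem \ref{global}. Put
$$\kappa=1-\gamma,\qquad b=\frac{p+1}{p-1}=\frac n2+\kappa,\qquad \alpha=\frac12+\frac{2\kappa(n-2)}{1-2\kappa}.$$
The exponent $\beta$ of Lemma \ref{smoothing} satisfies $b\beta=\frac12-\kappa$. The hypothesis $0<\kappa<\frac1{4n-6}$ says exactly that $\frac12<\alpha<1$. We shall choose constants $1\gg\eta\gg\delta\gg\eps>0$, in this order, depending only on $n$ and $p$.

Let $c_K=K^\gamma\|\vec u_K(0)\|_2$. This sequence is square summable and $\kappa>0$, so
$$\sum_{K\leq N}(K/N)^{2\kappa}c_K^2+\sum_{K\geq N}c_K^2\to0\qquad\text{as }N\to\infty .$$
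We also have $\|f\|_{p+1}^{p+1}\lesssim\|\nabla f\|_2^2\|f\|_{\dot H^\gamma}^P$. After rescaling $u$ we may therefore take $N=1$ and assume that
\begin{equation}\label{data}
E[v](0)+\sum_{K\geq1}c_K^2\leq\eps^2 .
\end{equation}

Let $w=u-v$. The quantity
$$\Xi(T)=\EE+\RR+\|w\|_{q_*}^2,$$
computed on $[0,T]$, is continuous in $T$, and $\Xi(0)\leq\eps^2$. We claim that
\begin{equation}\label{boot}
\Xi(T)\leq\delta^2\quad\Longrightarrow\quad\Xi(T)\lesssim\eps^2+\eta\delta^2 .
\end{equation}

This will prove the theorem. By continuity, \eqref{boot} gives $\Xi(T)\leq\delta^2$ for all $T<T^*$. Since $q_*\geq p+1$, the energy bound and Bernstein's inequality give $\|v(t)\|_{L^{q_*}_x}\lesssim1$. Hence $\|u\|_{q_*}^{q_*}\lesssim1+T$, and $T^*=\infty$ by Proposition \ref{known}.

From now on we assume $\Xi(T)\leq\delta^2$. Let $V=|v|^P+|w|^P$, so that $|u|^P\lesssim V$. Define
$$A_K=\sup_h\big\|(V^h)^{1/2}\vec u_K\big\|_2,\qquad B_K=\sum_L\min(1,L/K)A_L .$$
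By H\"older's inequality, $A_K\lesssim\|u\|_{q_*}^{P/2}\|\vec u_K\|_{q_0}$. Thus \eqref{besov} shows that $K^{\gamma-1/2}A_K$ is square summable, though as yet with no useful bound.

The function $\nabla u_L$ is the convolution of $u_L$ with a kernel of $L^1$ norm $O(L)$. Hence $\|(V^{h'})^{1/2}\nabla u_L\|_2\lesssim LA_L$. Summing in $L$, we obtain
\begin{equation}\label{diff}
\big\|(V^{h'})^{1/2}(u^h-u)\big\|_2\lesssim(1+K|h|)B_K\qquad\text{for all }h,h',K .
\end{equation}
The kernel $k_K$ of $P_K$ has mean zero, so $P_KF(u)=\int k_K(h)(F(u^h)-F(u))\,dh$. Moreover $|F(u^h)-F(u)|\lesssim(V^h+V)|u^h-u|$. By \eqref{diff} we can therefore write
\begin{equation}\label{rep}
\begin{gathered}
P_KF(u)=\int k_K(h)\big((V^h)^{1/2}g_h+V^{1/2}\tilde g_h\big)\,dh,\\
\int|k_K(h)|\big(\|g_h\|_2+\|\tilde g_h\|_2\big)\,dh\lesssim B_K .
\end{gathered}
\end{equation}

We apply Lemma \ref{smoothing} with $W_1,W_2$ equal to spatial translates of $|v|^P$. By Lemma \ref{flux} we may take $\Phi\lesssim\delta^2$. Call an interval $I\subset[0,T]$ \emph{$K$-good} if the operators of Lemma \ref{smoothing} have norm $O(\eta K)$ on $I$, for all such $W_1,W_2$.

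\begin{lemma}\label{good}
If $K\geq1$, then $[0,T]$ is $K$-good. If $K<1$, then $[0,T]$ can be partitioned into at most $2K^{1-2\alpha}$ intervals that are $K$-good.
\end{lemma}

\begin{proof}
Let $K\geq1$. By H\"older's inequality and the energy bound we may take $\omega\lesssim K^{n/b}\delta^{2/b}$. With $\Lambda=1$, the bound \eqref{smooth} is $O(K(K^{-2\kappa}\delta^2)^{1/b})$. This is $O(\eta K)$ if $\delta$ is small.

Let $K<1$. Since $P\leq2$, we may take $\omega=\mathfrak m^P$, where
$$\mathfrak m(t)=\sup_x\Big(K^n\int_{Q(x,1/K)}|v(t)|^2\Big)^{1/2}.$$
Proposition \ref{twoscale} with $R=1$ gives $\|\osc_\ell v\|_4\lesssim\ell^{(5-n)/4}\delta$ for $\ell\geq1$. By \eqref{osc2},
\begin{equation}\label{count}
\int_0^T\mathfrak m^4\,dt\lesssim K^{2n-5}\delta^4 .
\end{equation}
Choose
$$\Lambda=\eta^{-1/\beta}K^{-4\kappa/(1-2\kappa)},$$
so that the second term of \eqref{smooth} is $O(\eta K)$. By H\"older's inequality, the first term is at most $(\Lambda/K)^{1-P/4}(\int_I\mathfrak m^4)^{P/4}$. Hence $I$ is $K$-good provided that
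$$\int_I\mathfrak m^4\,dt\leq\eta^{4/P}K^{8/P-1}\Lambda^{1-4/P}.$$
Recall that $4/P=n-2+2\kappa$. By \eqref{count}, we can partition $[0,T]$ into at most
$$1+C\eta^{-4/P}\delta^4K^{-4\kappa}\Lambda^{n-3+2\kappa}\leq1+C_\eta\delta^4K^{1-2\alpha}$$
such intervals. Now take $\delta$ small depending on $\eta$.
\end{proof}

\begin{lemma}\label{weighted}
On a $K$-good interval we have, for all $h,h'$,
\begin{align}
\big\|(V^h)^{1/2}U_K(t)f\big\|_2&\lesssim(\eta K)^{1/2}\|f\|_2,\label{w1}\\
\big\|(V^h)^{1/2}\DD_K\big((V^{h'})^{1/2}g\big)\big\|_2&\lesssim\eta K\|g\|_2,\label{w2}\\
\big\|\DD_K\big((V^h)^{1/2}g\big)\big\|_{q_*}&\lesssim K^\gamma(\eta K)^{1/2}\|g\|_2 .\label{w3}
\end{align}
\end{lemma}

\begin{proof}
Each weight is a sum of a translate of $|v|^P$ and a translate of $|w|^P$, and we treat the pieces separately. If $\delta$ is small, H\"older's inequality shows that multiplication by $|w^h|^{P/2}$ maps $L^{q_0}\to L^2$ and $L^2\to L^{q_0'}$ with norm at most $\delta^{P/2}\leq\eta^{1/2}$.

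For $|v|^P$, the estimate \eqref{w1} follows from the definition of a good interval by the $TT^*$ method. For $|w|^P$ it follows from \eqref{strich}.

In \eqref{w2}, the case of two $v$ weights holds by definition, and the case of two $w$ weights follows from \eqref{strich}. For the mixed cases, first drop the restriction $t'<t$. The operator then factors through $L^2_x$, and is bounded by \eqref{w1}, \eqref{strich} and their duals. The relevant time exponents are $L^{q_0'}_t\to L^2_t$ or $L^2_t\to L^{q_0}_t$. The Christ--Kiselev lemma therefore restores the restriction.

The same argument with exponents $L^2_t\to L^{q_*}_t$ proves \eqref{w3}.
\end{proof}

Suppose that $[0,T]$ is partitioned into $K$-good intervals with left endpoints $t_j$. Apply Duhamel's formula on each interval, and insert \eqref{rep}. For each fixed $g_h$ and $\tilde g_h$, square-sum \eqref{w2} over the intervals. Together with \eqref{w1} this gives
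$$A_K\lesssim(\eta K)^{1/2}\Big(\sum_j\|\vec u_K(t_j)\|_2^2\Big)^{1/2}+\eta B_K .$$
For $K<1$ we have $u_K=P_Kv$, so $\|\vec u_K(t)\|_2\lesssim\delta/K$ at all times. By Lemma \ref{good},
\begin{equation}\label{rec}
A_K\lesssim\eta B_K+\eta^{1/2}\times\begin{cases}\delta K^{-\alpha},&K<1,\\ c_KK^{\frac12-\gamma},&K\geq1.\end{cases}
\end{equation}

Let $\sigma_K=K^{-\alpha}$ for $K<1$ and $\sigma_K=K^{\frac12-\gamma}$ for $K\geq1$. Define
$$\|A\|_*=\sup_{K<1}\frac{A_K}{\sigma_K}+\Big(\sum_{K\geq1}\frac{A_K^2}{\sigma_K^2}\Big)^{1/2}.$$
This is finite, because $K^{\gamma-1/2}A_K$ is square summable and $\alpha>\gamma-\frac12$. With $c=\min(1-\alpha,\gamma-\frac12)>0$ we have
$$\min(1,L/K)\frac{\sigma_L}{\sigma_K}\leq\min(L/K,K/L)^c .$$
Hence $\|B\|_*\lesssim\|A\|_*$. This is where the condition $\alpha<1$ is used. By \eqref{rec} and \eqref{data}, $\|A\|_*\lesssim\eta\|A\|_*+\eta^{1/2}\delta$. For small $\eta$ we conclude that
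\begin{equation}\label{AB}
\|A\|_*+\|B\|_*\lesssim\eta^{1/2}\delta .
\end{equation}

We can now estimate the three terms of $\Xi(T)$. Since $w=\int k(h)(u-u^h)\,dh$ and $D_h=(u^h-u)+w$, \eqref{diff} gives
$$\big\|(V^{h'})^{1/2}D_h\big\|_2\lesssim(1+|h|)B_1 .$$
Similarly $\|(V^{h'})^{1/2}\partial v\|_2\lesssim\sum_{L\leq1}LA_L\leq B_1$. We also have $|D_h|^P\lesssim V^h+V$. From \eqref{H}, \eqref{R}, Cauchy--Schwarz and \eqref{AB},
$$\EE+\RR\lesssim\eps^2+B_1^2\lesssim\eps^2+\eta\delta^2 .$$

Finally, for $K\geq1$ the whole interval $[0,T]$ is $K$-good. By \eqref{strich}, \eqref{rep} and \eqref{w3},
$$\|u_K\|_{q_*}\lesssim c_K+K^{\gamma-\frac12}B_K .$$
Since $q_*\geq2$, Littlewood--Paley theory, \eqref{data} and \eqref{AB} give
$$\|w\|_{q_*}^2\lesssim\sum_{K>1}\|u_K\|_{q_*}^2\lesssim\eps^2+\eta\delta^2 .$$
This establishes \eqref{boot}, and with it Theorem \ref{global}. \qed

\begin{thebibliography}{99}

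\bibitem{BG} H. Bahouri, P. G\'erard, \emph{High frequency approximation of solutions to critical nonlinear wave equations}, Amer. J. Math. \textbf{121} (1999).

\bibitem{Bo} J. Bourgain, \emph{Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity}, Internat. Math. Res. Notices (1998).

\bibitem{BCLPZ} A. Bulut, M. Czubak, D. Li, N. Pavlovi\'c, X. Zhang, \emph{Stability and unconditional uniqueness of solutions for energy critical wave equations in high dimensions}, arXiv:0911.4534.

\bibitem{CK} M. Christ, A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. \textbf{179} (2001).

\bibitem{CW} M. Christ, M. Weinstein, \emph{Dispersion of small amplitude solutions of the generalized Korteweg--de Vries equation}, J. Funct. Anal. \textbf{100} (1991).

\bibitem{CGT} J. Colliander, M. Grillakis, N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. \textbf{62} (2009).

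\bibitem{Imethod} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation}, Math. Res. Lett. \textbf{9} (2002).

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. \textbf{57} (2004).

\bibitem{D1} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\geq3$}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem{D2} B. Dodson, \emph{Global well-posedness and scattering for the radial, defocusing, cubic nonlinear wave equation}, arXiv preprint (2018).

\bibitem{D3} B. Dodson, \emph{Global well-posedness for the radial, defocusing, nonlinear wave equation for $3<p<5$}, arXiv preprint (2018).

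\bibitem{DLMM} B. Dodson, A. Lawrie, D. Mendelson, J. Murphy, \emph{Scattering for defocusing energy subcritical nonlinear wave equations}, Anal. PDE \textbf{13} (2020).

\bibitem{GSV} J. Ginibre, A. Soffer, G. Velo, \emph{The global Cauchy problem for the critical non-linear wave equation}, J. Funct. Anal. \textbf{110} (1992).

\bibitem{Gr} M. Grillakis, \emph{Regularity for the wave equation with a critical nonlinearity}, Comm. Pure Appl. Math. \textbf{45} (1992).

\bibitem{Kato} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966).

\bibitem{KT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998).

\bibitem{KPV} C. Kenig, G. Ponce, L. Vega, \emph{Global well-posedness for semi-linear wave equations}, Comm. Partial Differential Equations \textbf{25} (2000).

\bibitem{LS} H. Lindblad, C. D. Sogge, \emph{On existence and scattering with minimal regularity for semilinear wave equations}, J. Funct. Anal. \textbf{130} (1995).

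\bibitem{MZ} C. Miao, B. Zhang, \emph{$H^s$-global well-posedness for semilinear wave equations}, J. Math. Anal. Appl. \textbf{283} (2003).

\bibitem{Mor} C. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. London Ser. A \textbf{306} (1968).

\bibitem{Nak} K. Nakanishi, \emph{Scattering theory for the nonlinear Klein--Gordon equation with Sobolev critical power}, Internat. Math. Res. Notices (1999).

\bibitem{PV} F. Planchon, L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem{Roy} T. Roy, \emph{Adapted linear-nonlinear decomposition and global well-posedness for solutions to the defocusing cubic wave equation on $\R^3$}, Discrete Contin. Dyn. Syst. \textbf{24} (2009).

\bibitem{SS} J. Shatah, M. Struwe, \emph{Well-posedness in the energy space for semilinear wave equations with critical growth}, Internat. Math. Res. Notices (1994).

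\bibitem{Sus} L. Susskind, \emph{Model of self-induced strong interactions}, Phys. Rev. \textbf{165} (1968).

\bibitem{Tao} T. Tao, \emph{Low regularity semi-linear wave equations}, Comm. Partial Differential Equations \textbf{24} (1999); arXiv:math/9709222.

\bibitem{Tao06} T. Tao, \emph{Spacetime bounds for the energy-critical nonlinear wave equation in three spatial dimensions}, Dyn. Partial Differ. Equ. \textbf{3} (2006).

\bibitem{TVZ} T. Tao, M. Visan, X. Zhang, \emph{The nonlinear Schr\"odinger equation with combined power-type nonlinearities}, Comm. Partial Differential Equations \textbf{32} (2007).

\end{thebibliography}
\end{document}
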